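\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand\bbR{\mathbb R}
\newcommand\bbC{\mathbb C}
\newcommand\bbZ{\mathbb Z}
\newcommand\pa{\partial}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cH{\mathcal H}
\newcommand\cI{\mathcal I}
\newcommand\cN{\mathcal N}
\newcommand\cL{\mathcal L}
\newcommand\cB{\mathcal B}
\newcommand\tx{\tilde x}
\newcommand\loc{\operatorname{loc}}
\newcommand\Div{\operatorname{div}}
\newcommand\Id{\operatorname{Id}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Internal Waves Radiated by a Convex Body:\\
Radiation Conditions, Uniqueness and Limiting Absorption}
\author{Claude}
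\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A body that oscillates in an unbounded stratified fluid, below the buoyancy
frequency, generates a field that solves a hyperbolic equation in the space
variables, with a boundary condition on a closed surface. This problem has been
solved explicitly for special shapes, such as ellipsoids. We show that, for every
smooth body of positive curvature in $\bbR^3$ and every such frequency, it has
exactly one outgoing solution with smooth boundary values. This solution is the
limiting absorption solution, it gives the long time limit of the pressure in the
initial value problem, and it carries to infinity all of the work done by the
body. The main step is an estimate, uniform in the absorption, across the curves
where the boundary is characteristic. We also show that the internal wave operator
has purely absolutely continuous spectrum outside of any convex body, smooth or not.
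\end{abstract}

\tableofcontents

\section{Introduction}\label{sec1}
A body that oscillates in a stably stratified fluid sends out \emph{internal
gravity waves}. This is the standard laboratory model for the generation of
internal tides by ocean topography, and it produces the `St.~Andrew's cross'
observed in~\cite{MR}. In the usual idealization the fluid is inviscid, fills the
exterior $\Omega=\bbR^3\setminus K$ of a compact body, and has a constant
buoyancy frequency, which we take to be $1.$ Write $x=(x',z),$ with $z$ vertical,
and let $\nu$ be the unit normal to $\pa K$ pointing into the fluid. The
velocity, buoyancy and pressure satisfy the linearized Boussinesq equations
\begin{equation}\label{bouss}
\pa_t\mathbf v=-\nabla p+be_3,\quad \pa_tb=-\mathbf v\cdot e_3,\quad
\Div\mathbf v=0,\qquad \nu\cdot\mathbf v|_{\pa K}=e^{-i\omega t}g.
\end{equation}
The function $g$ describes the motion of the body. As in~\cite{Voisin91}, we
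represent the fields by a scalar potential,
\begin{equation}\label{pot}
\mathbf v=(\pa_t^2\nabla+\nabla')\psi,\qquad b=-\pa_t\pa_z\psi,\qquad
p=-(\pa_t^2+1)\pa_t\psi,
\end{equation}
where $\nabla'$ is the horizontal gradient. For $\zeta\in\bbC$ set
\[
A_\zeta=\operatorname{diag}(1-\zeta,1-\zeta,-\zeta),\qquad
L_\zeta=\Div A_\zeta\nabla,\qquad N_\zeta=\nu\cdot A_\zeta\nabla.
\]
A time harmonic potential $\psi=e^{-i\omega t}u$ gives a solution
of~\eqref{bouss} if, with $\lambda=\omega^2,$
\begin{equation}\label{bvp}
L_\lambda u=0\text{ in }\Omega,\qquad N_\lambda u=g\text{ on }\pa K.
\end{equation}

If $\lambda>1,$ then~\eqref{bvp} is an elliptic problem, and no waves are
radiated. If $0<\lambda<1,$ then $L_\lambda$ is a wave operator, with $z$ in the
role of time. The boundary of a smooth, strictly convex body consists of two
space-like caps and a time-like belt. They are separated by the \emph{critical
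curves}
\begin{equation}
\Gamma=\{x\in\pa K:\:A_\lambda\nu\cdot\nu=0\},
\end{equation}
along which the boundary is characteristic, and $N_\lambda$ is a tangential
derivative. Thus~\eqref{bvp} is neither a Cauchy problem nor a standard mixed
problem. A wave reflected near $\Gamma$ can have its wave number increased by an
arbitrarily large factor, and there are glancing rays at every point of the
belt. Even for a sphere the velocity is, in general, not locally square integrable.

This problem has a long history in the Fluid Mechanics literature. The standard
method, see~\cite{Hurley72}, is to solve the elliptic problem and continue the
answer analytically in the frequency. This has been carried out for elliptic
cylinders~\cite{Hurley97}, spheroids~\cite{LaiLee} and triaxial
ellipsoids~\cite{Voisin24}. Boundary integral formulations for other shapes are
given in~\cite{MLS} and~\cite{Voisin21}, and radiation conditions are discussed
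in~\cite{MLS}. Transient problems are the subject of~\cite{GS}. These works leave
open whether, for a body of general shape, the continuation has a limit at real
frequencies, and whether a radiation condition singles out one solution.

In the Mathematics literature, limiting absorption principles for internal waves
are known for models without boundary~\cite{CdVSR,DZ,Patel}, for planar domains
with Morse--Smale ray dynamics~\cite{DWZ}, and for planar channels with a
subcritical bottom~\cite{LWW1,LWW2}. The results with boundary use the fact that,
in the plane, there are only two characteristic directions. In three dimensions
the spectral theory is understood inside of an ellipsoid, see~\cite{CdVV}. The
analogous hyperbolic equation for a metamaterial is treated, in free space,
in~\cite{CK}. We do not know of an earlier existence and uniqueness theorem
for~\eqref{bvp} that applies to a general strictly convex body.

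The purpose of this paper is to prove such a theorem, together with the limiting
absorption and limiting amplitude principles. We assume that $\pa K$ is smooth
and has positive Gauss curvature. No symmetry or analyticity is needed, and there
are no exceptional frequencies in $(0,1).$ Although the field is singular in the
fluid, its boundary values turn out to be smooth, even across $\Gamma.$

The proof adapts several known techniques. We first deform $\Omega$ into
$\bbC^3,$ keeping $\pa K$ fixed. This is modeled on complex scaling up to the
boundary of a convex obstacle, which was developed for the Helmholtz equation by
Harg\'e--Lebeau~\cite{HL} and Sj\"ostrand--Zworski~\cite{SZ}. For internal waves,
J\'ez\'equel and Wang~\cite{JW} use a different deformation, which moves the
boundary of an analytic planar domain. Away from $\Gamma$ our deformed equation
is subelliptic, and we use an induction in the manner of Kohn and
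Nirenberg~\cite{KN}. At $\Gamma$ the deformation is not enough. There a positive
commutator argument, of the kind introduced by Mourre~\cite{Mourre}
(see also~\cite{Gerard}), gives regularity in a half space of boundary
frequencies. The commutator is positive for a whole family of vector fields, and
the corresponding half spaces miss only one ray. This ray is not glancing, and we
treat it with a boundary layer expansion.

Section~\ref{sec2} describes radiation in the absence of a body. In
Section~\ref{sec3} we define outgoing solutions of~\eqref{bvp}, prove their
uniqueness, and state the existence theorem. Section~\ref{sec4} contains the
uniform estimate. In Section~\ref{sec5} we deduce from it the limiting absorption
and limiting amplitude principles. The appendix treats the spectral problem for
an arbitrary convex body.
\smallskip

\centerline{\bf Notational Conventions}
\begin{enumerate}
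\item Except in Lemma~\ref{lem.uc} and the appendix, $K$ is convex, and $\pa K$
  is $\cC^\infty$ with positive Gauss curvature. We fix $R$ with
  $K\subset\{|x|<R\}.$
\item We write $\zeta=\lambda+i\sigma,$ where $0\leq\sigma\leq1,$ and $\lambda$
  lies in a compact interval $\cI\subset(0,1).$ Constants may depend on $\cI,$ but
  not on $\zeta,$ unless we say otherwise.
\item The dot product on $\bbC^3$ is bilinear, and $\langle\cdot,\cdot\rangle$ is
  an inner product, linear in its first argument. We write
  $\langle\xi\rangle=(1+|\xi|^2)^{\frac12},$ and $D'=-i\nabla'.$
\item $\cH$ is the space of $u\in L^6(\Omega)$ with $\nabla u\in L^2(\Omega),$
  with the Hilbert space norm $\|\nabla u\|_{L^2}.$
\end{enumerate}

\section{Obstacle-free radiation}\label{sec2}
Let $q_\zeta=(\zeta^{-1}-1)^{\frac12},$ with $\Re q_\zeta>0$ and
$\Im q_\zeta\leq 0,$ so that $L_\zeta=-\zeta(\pa_z^2+q_\zeta^2|D'|^2).$ We
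define a fundamental solution, $E_\zeta,$ by its Fourier transform in $x':$
\begin{equation}\label{fund}
\widetilde E_\zeta(\xi',z)=\frac{e^{-iq_\zeta|\xi'||z|}}{2i\zeta q_\zeta|\xi'|}.
\end{equation}
This formula shows that $E_\zeta$ is a Lipschitz function of $\zeta,$ up to the
real axis, with values in $H^{-m}_{\loc}(\bbR^3)$ for $m$ large. For $\zeta<0$
it is a Newtonian potential. By analytic continuation, if $\sigma>0,$ then
\begin{equation}\label{fund2}
\widehat E_\zeta(\xi)=-(A_\zeta\xi\cdot\xi)^{-1},\qquad
E_\zeta(x)=C_\zeta\,(A_\zeta^{-1}x\cdot x)^{-\frac12}.
\end{equation}
Here $C_\zeta$ is bounded, and the square root is taken in the upper half plane.

A plane wave with wave vector $\xi$ has frequency $\omega=|\xi'|/|\xi|.$ Its
vertical group velocity is positive exactly when $\xi_3<0.$ The radiation
condition therefore fixes the sign of the vertical frequency, above and below the
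source. We measure amplitudes in $\dot H^{\frac12}(\bbR^2)\subset L^4(\bbR^2),$
with $\|a\|_{\frac12}^2=(2\pi)^{-2}\int|\xi'||\hat a|^2d\xi'.$

\begin{definition}[{\bf Radiation condition}]\label{def.out}
A distribution $u$ is \emph{outgoing} at $\lambda$ if there are
$a_\pm\in\dot H^{\frac12}(\bbR^2)$ so that
\begin{equation}
u(\cdot,z)=e^{-iq_\lambda|z||D'|}a_\pm\quad\text{for }\pm z\text{ sufficiently large.}
\end{equation}
\end{definition}

\begin{lemma}\label{lem.free}
Let $\rho$ be a distribution supported in $\{|x|<R\},$ with
$|\hat\rho(\xi)|\leq C_\rho\langle\xi\rangle^{-1}.$
\begin{enumerate}
\item For $\gamma<1,$ the $H^\gamma$-norm of $E_\zeta*\rho$ on any fixed ball is
  $O(C_\rho).$ The map $\zeta\mapsto E_\zeta*\rho$ is H\"older continuous in this
  norm.
\item $U=E_\lambda*\rho$ is the only outgoing solution of $L_\lambda U=\rho$ in
  $\cD'(\bbR^3).$
\item The pairing of $U$ with $\bar\rho$ satisfies
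\begin{equation}\label{flux0}
\Im\int U\bar\rho=-\sqrt{\lambda(1-\lambda)}\,
\bigl(\|a_+\|_{\frac12}^2+\|a_-\|_{\frac12}^2\bigr).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
On a fixed ball we can replace $E_\zeta$ by $\chi(z)E_\zeta,$ for some
$\chi\in\cC_c^\infty(\bbR).$ Integrating by parts once on each half line
$\pm z>0,$ we find that
\[
|\widehat{\chi E_\zeta}(\xi)|\leq
C|\xi'|^{-1}\bigl\langle|\xi_3|-|\xi'|\Re q_\zeta\bigr\rangle^{-1}.
\]
The part of $(\chi E_\zeta)*\rho$ with $|\xi'|\geq1$ therefore has squared
$H^\gamma$-norm at most $CC_\rho^2\int_{|\xi'|\geq1}|\xi'|^{2\gamma-4}d\xi',$
which is finite. As $|\xi'|^{-1}$ is locally integrable, the remaining part and
its gradient are bounded functions of $x'$ with values in $L^2(\bbR_z).$ This
gives the bound in 1. The H\"older continuity follows by interpolation with the
Lipschitz bound in a negative Sobolev space.

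By~\eqref{fund}, $U$ is outgoing, with
\begin{equation}\label{ampl}
\hat a_\pm(\xi')=\frac{\hat\rho(\xi',\mp q_\lambda|\xi'|)}{2i\lambda q_\lambda|\xi'|}.
\end{equation}
The difference of two outgoing solutions solves the wave equation in $\bbR^3.$ By
uniqueness for the Cauchy problem it equals both $e^{-iq_\lambda z|D'|}b_+$ and
$e^{iq_\lambda z|D'|}b_-,$ for all $z,$ where $b_\pm\in\dot H^{\frac12}.$ Taking
Fourier transforms we see that $b_\pm=0.$

Since $\rho\in H^{-\gamma}$ for $\gamma>\frac12,$ part 1 shows that the pairing
in~\eqref{flux0} is defined, and is the limit of those for $\sigma>0.$
By~\eqref{fund2}, in polar coordinates,
\[
\Im\int(E_\zeta*\rho)\bar\rho=-\frac1{(2\pi)^3}\int_{S^2}
\left[\int_0^\infty|\hat\rho(t\theta)|^2dt\right]
\frac{\sigma\,d\theta}{(A_\lambda\theta\cdot\theta)^2+\sigma^2}.
\]
The bracket is continuous in $\theta,$ so the limit is
$-\pi(2\pi)^{-3}\int|\hat\rho|^2\delta(A_\lambda\xi\cdot\xi)d\xi.$ We now use
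$\delta(A_\lambda\xi\cdot\xi)=(2\lambda q_\lambda|\xi'|)^{-1}\sum_\pm\delta(\xi_3\pm q_\lambda|\xi'|)$
and~\eqref{ampl} to obtain~\eqref{flux0}.
\end{proof}

The next lemma is a substitute for unique continuation.

\begin{lemma}\label{lem.uc}
Let $K$ be any compact convex set, and $0<\lambda<1.$ If
$u\in\cD'(\bbR^3\setminus K)$ solves $L_\lambda u=0,$ and vanishes for $|z|$
large, then $u=0.$
\end{lemma}
\begin{proof}
By finite speed of propagation $u$ also vanishes for $|x'|$ large. Let
$K_\epsilon$ be the closed $\epsilon$-neighborhood of $K,$ and let $\chi$ be a
smooth function that is $0$ near $K$ and $1$ outside of $K_\epsilon.$ Then
$\chi u$ has compact support, and $L_\lambda(\chi u)$ is supported in
$K_\epsilon.$ The supports of a compactly supported distribution and of its image
under a non-zero constant coefficient operator have the same convex hull,
see~\cite[Theorem 7.3.2]{Horm}. Hence $u=0$ outside of $K_\epsilon,$ for every
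$\epsilon>0.$
\end{proof}

\section{Radiation Conditions for a Convex Body}\label{sec3}
Because the solution has singularities that reach the boundary at $\Gamma,$ we
state~\eqref{bvp} in the form of Green's identity. For $f,g\in\cC^\infty(\pa K)$
define the distribution
\[
\rho_\zeta(f,g):\varphi\longmapsto\int_{\pa K}(g\varphi-fN_\zeta\varphi)\,dS.
\]

\begin{definition}\label{def.reg}
A function $u\in L^1_{\loc}(\overline\Omega)$ is a \emph{regular solution}
of~\eqref{bvp} if there is an $f\in\cC^\infty(\pa K)$ so that
\begin{equation}
L_\lambda(1_\Omega u)=\rho_\lambda(f,g)\quad\text{in }\cD'(\bbR^3).
\end{equation}
We call $f$ the \emph{boundary value} of $u.$
\end{definition}

Testing with functions that vanish on $\pa K,$ we see that $u$ determines
$(A_\lambda\nu\cdot\nu)f,$ and therefore $f.$ Let $F\in\cC_c^\infty(\{|x|<R\})$
be the extension of $f$ given by a fixed continuous linear extension operator.
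Green's identity shows that
\begin{equation}\label{decomp}
\rho_\zeta(f,g)=L_\zeta(1_\Omega F)+\rho',\quad\text{where}\quad
\rho'=(g-N_\zeta F)\,dS-1_\Omega L_\zeta F.
\end{equation}
The Fourier transform of $\rho'$ is $O(\langle\xi\rangle^{-1}).$ For the first
term this follows by stationary phase, as the curvature does not vanish, and for
the second by an integration by parts. The constant is bounded by finitely many
derivatives of $f$ and $g.$ Hence Lemma~\ref{lem.free} applies to the last term in
\begin{equation}\label{decomp2}
E_\zeta*\rho_\zeta(f,g)=1_\Omega F+E_\zeta*\rho'.
\end{equation}

\subsection{Uniqueness and the Energy Identity}
\begin{theorem}\label{thm1}
Let $0<\lambda<1,$ and let $u$ be a regular, outgoing solution of~\eqref{bvp}.
Then $u\in H^\gamma_{\loc}(\overline\Omega)$ for all $\gamma<1,$ its trace on
$\pa K$ is $f,$ and
\begin{equation}\label{flux}
\Im\int_{\pa K}g\bar f\,dS=\sqrt{\lambda(1-\lambda)}\,
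\bigl(\|a_+\|_{\frac12}^2+\|a_-\|_{\frac12}^2\bigr).
\end{equation}
If $g=0,$ then $u=0.$
\end{theorem}
\begin{remark}
The mean power supplied by the body is $\frac12\omega(1-\omega^2)$ times the left
hand side of~\eqref{flux}. The identity says that none of it is lost at the
critical curves.
\end{remark}
\begin{proof}
By~\eqref{decomp} and Lemma~\ref{lem.free}, $U'=1_\Omega(u-F)$ equals
$E_\lambda*\rho',$ and so belongs to $H^\gamma_{\loc}(\bbR^3)$ for
$\frac12<\gamma<1.$ It vanishes on $K,$ hence its trace on $\pa K$ is zero, and
the trace of $u$ is $f.$ Using Definition~\ref{def.reg}, with the test function
$\bar F,$ we obtain
\begin{align*}
\int U'\overline{\rho'}&=-\int_\Omega(u-F)L_\lambda\bar F\\
&=-\int_{\pa K}(g\bar f-fN_\lambda\bar F)-\int_{\pa K}fN_\lambda\bar F
-\int_\Omega A_\lambda\nabla F\cdot\nabla\bar F.
\end{align*}
The terms containing $N_\lambda\bar F$ cancel, and the last integral is real. Thus
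\eqref{flux} follows from~\eqref{flux0}. If $g=0,$ then $a_\pm=0,$ and
Lemma~\ref{lem.uc} shows that $u=0.$
\end{proof}

\subsection{The Problem with Absorption}
If $\sigma>0,$ then
$\Im\int A_\zeta\nabla u\cdot\nabla\bar u=-\sigma\|\nabla u\|^2.$ By the
Lax--Milgram lemma there is a unique $u_\zeta\in\cH$ with
\begin{equation}\label{var}
\int_\Omega A_\zeta\nabla u_\zeta\cdot\nabla\varphi=-\int_{\pa K}g\varphi\,dS
\quad\text{for all }\varphi\in\cH.
\end{equation}
This is a coercive elliptic problem, so $u_\zeta$ is smooth on $\overline\Omega.$
It solves $L_\zeta u_\zeta=0,$ $N_\zeta u_\zeta=g,$ and depends holomorphically
on $\zeta.$ With $f_\zeta=u_\zeta|_{\pa K},$ Green's representation reads
\begin{equation}\label{green}
1_\Omega u_\zeta=E_\zeta*\rho_\zeta(f_\zeta,g).
\end{equation}
Our main result describes the limit as the absorption is removed.

\begin{theorem}\label{thm2}
For every $g\in\cC^\infty(\pa K)$ and every $\lambda\in(0,1),$ the
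problem~\eqref{bvp} has a unique regular, outgoing solution, $u_\lambda.$ As
$\zeta\to\lambda$ from the upper half plane,
\begin{equation}
u_\zeta\to u_\lambda\text{ in }H^\gamma_{\loc}(\overline\Omega)\text{ for all }\gamma<1,
\quad\text{and}\quad f_\zeta\to f_\lambda\text{ in }\cC^\infty(\pa K).
\end{equation}
In each seminorm of these spaces, $u_\zeta$ and $f_\zeta$ are locally H\"older
continuous functions of $\zeta,$ up to the interval $(0,1).$
\end{theorem}
\begin{remark}
Taking $g=\nu_j,$ we see that the added mass coefficients, which are determined
by $\int_{\pa K}\nu_if_\lambda\,dS,$ exist and are H\"older continuous at all
frequencies $0<\omega<1.$ The theorem also solves the problem of scattering a
smooth incident wave $u^{\operatorname{in}}$ by a fixed body: take
$g=-N_\lambda u^{\operatorname{in}}.$
\end{remark}

\section{Uniform Estimates for the Boundary Values}\label{sec4}
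In this section $\sigma>0,$ and we write $u,f$ for $u_\zeta,f_\zeta.$ All
functions are smooth, and the issue is only the uniformity of the estimates. We
say that a quantity is \emph{controlled} if it is bounded by
\[
\cN=C\bigl(\|f\|_{L^2(\pa K)}+\|g\|_{H^{m'}(\pa K)}\bigr),
\]
for some $C$ and $m'$ that do not depend on $g$ or $\zeta.$ These may change from
line to line. Our goal is the following.

\begin{lemma}\label{lem.key}
There is a $\sigma_0>0$ so that, for $\lambda\in\cI$ and $0<\sigma\leq\sigma_0,$
every norm $\|f\|_{H^m(\pa K)}$ is controlled.
\end{lemma}

By compactness, we may assume that $\lambda$ lies in a small neighborhood of a
given point. The coordinates used below depend smoothly on $\lambda.$

\subsection{A Complex Deformation}
Let $r(x)$ be the distance from $x$ to $K,$ and extend $\nu$ by $\nu=\nabla r.$
Both are smooth on the collar $\cC=\{x\in\overline\Omega:\:r\leq1\}.$ Set
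\[
W=A_\lambda\nu,\qquad s=W\cdot\nu,
\]
so that $\Gamma=\{r=s=0\}.$ We also regard $W$ as a derivative. Because the
curvature is positive, the Hessian $S=\nu\otimes\nu+r\nabla^2r$ of $r^2/2$ satisfies
\begin{equation}\label{hess}
S\vartheta\cdot\bar\vartheta\geq c\bigl(|\nu\cdot\vartheta|^2+r|\vartheta|^2\bigr)
\quad\text{on }\cC,\text{ for }\vartheta\in\bbC^3.
\end{equation}
For a small $\eta>0,$ which is fixed at the end of the section, define
\begin{equation}
\begin{gathered}
\Phi(x)=x+i\eta\,r(x)W(x),\qquad J=D\Phi=\Id+i\eta A_\lambda S,\\
j=\det J,\qquad M=J^{-1}A_\zeta J^{-T}.
\end{gathered}
\end{equation}
Note that $\Phi$ fixes each point of $\pa K.$

\begin{lemma}\label{lem.def}
If $\eta$ and $\sigma$ are small, then $u$ continues analytically along the
segment from $x$ to $\Phi(x),$ for $0<r(x)\leq 1.$ The function $v=u\circ\Phi$
and the matrix $M$ have the following properties.
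\begin{enumerate}
\item For each $\alpha$ there is an $N$ so that $\sup r^N|\pa^\alpha v|$ is
  controlled.
\item $v\in\cC^\infty(\cC),$ and $\Div(jM\nabla v)=0.$ On $\pa K$ we have $v=f$
  and $j\nu\cdot M\nabla v=g.$
\item For $\xi\in\bbC^3,$ and a $c>0$ that does not depend on $\eta,$
\begin{equation}\label{diss}
-\Im(M\xi\cdot\bar\xi)\geq c\eta\bigl(|W\cdot\xi|^2+r|\xi|^2\bigr).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
If $\tx\in K,$ then convexity gives $|x-\tx|\geq\nu(x)\cdot(x-\tx)\geq r(x).$ We have
\[
\Re A_\zeta^{-1}=A_\lambda^{-1}+O(\sigma^2),\qquad
\Im A_\zeta^{-1}=\sigma(A_\lambda^2+\sigma^2)^{-1}.
\]
Hence, with $X=\Phi(x),$
\begin{equation}\label{imQ}
\begin{split}
\Im\bigl[A_\zeta^{-1}(X-\tx)\cdot(X-\tx)\bigr]
&\geq\sigma\bigl(\tfrac12-C\eta^2-C\eta\sigma\bigr)|x-\tx|^2+2\eta r\,\nu\cdot(x-\tx)\\
&\geq\tfrac14\sigma|x-\tx|^2+2\eta r^2.
\end{split}
\end{equation}
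This remains true if $\eta$ is decreased to $0.$ By~\eqref{fund2}
and~\eqref{green}, the continuation is given by
\begin{equation}\label{layer}
u(X)=\int_{\pa K}\bigl[g(\tx)E_\zeta(X-\tx)-f(\tx)N_{\zeta,\tx}E_\zeta(X-\tx)\bigr]dS(\tx).
\end{equation}
The term $2\eta r^2$ in~\eqref{imQ} gives 1.

To prove 2 we fix $\sigma>0.$ Let $x_0$ be the point of $\pa K$ nearest to $x.$
As a function of $\tx,$ the kernel $E_\zeta(X-\tx)$ is annihilated by $L_\zeta$
near $K.$ We can therefore replace $f(\tx)$ by $f(\tx)-f(x_0)$ in~\eqref{layer}.
By~\eqref{imQ} the integrand is then $O(|x_0-\tx|^{-1}),$ both for $X=\Phi(x)$
and for $X=x.$ It follows that $u(\Phi(x))-u(x)\to0$ uniformly as $r\to0.$ Each
derivative $\pa^\alpha u$ is also a decaying solution, smooth on
$\overline\Omega,$ so the same argument applies to it. Thus
$(\pa^\alpha u)\circ\Phi$ is continuous on $\cC,$ and equals $\pa^\alpha u$ on
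$\pa K.$ The chain rule now shows that $v$ is smooth, and that
$\Div(jM\nabla v)=j\,(L_\zeta u)\circ\Phi=0.$ On $\pa K$ we have
$J=\Id+i\eta W\otimes\nu,$ so $J^T\nu=j\nu,$ and
$j\nu\cdot M\nabla v=\nu\cdot A_\zeta\nabla u=g.$

For 3, write $M=M'-i\sigma J^{-1}J^{-T},$ where $M'=J^{-1}A_\lambda J^{-T}.$ For
small $\eta$ the second term makes a non-negative contribution to the left side
of~\eqref{diss}. If $\vartheta=M'\xi,$ then
\[
\xi=J^TA_\lambda^{-1}J\vartheta=(A_\lambda^{-1}+2i\eta S-\eta^2SA_\lambda S)\vartheta,
\]
and hence $-\Im(M'\xi\cdot\bar\xi)=2\eta S\vartheta\cdot\bar\vartheta.$ Moreover
$|\xi|\leq C|\vartheta|,$ and
$|W\cdot\xi|=|\nu\cdot A_\lambda\xi|\leq|\nu\cdot\vartheta|+C|S\vartheta|.$ As
$|S\vartheta|^2\leq CS\vartheta\cdot\bar\vartheta,$ the inequality follows
from~\eqref{hess}.
\end{proof}

In weak form, for $\varphi$ vanishing near $r=1,$ the deformed problem is
\begin{equation}\label{weak}
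\int M\nabla v\cdot\nabla\bar\varphi=\int(\beta\cdot\nabla v)\bar\varphi
-\int_{\pa K}j^{-1}g\bar\varphi,\qquad\beta=j^{-1}M\nabla j=O(\eta).
\end{equation}
Both~\eqref{diss} and~\eqref{weak} keep their form under a real change of
coordinates, if the volume density is included in the coefficients.

\subsection{Away from the Critical Curves}
\begin{lemma}\label{lem.away}
For each $\epsilon>0,$ all derivatives of $v$ are controlled on the set
$\{x\in\cC:\:r+|s|\geq\epsilon\}.$
\end{lemma}
\begin{proof}
Away from $\pa K$ this is part 1 of Lemma~\ref{lem.def}. Near a boundary point
with $s\neq0,$ the field $W$ is transverse to $\pa K.$ There are coordinates
$(y,t)\in O\times[0,t_0]$ in which $W=\pm\pa_t,$ and $t$ is comparable to $r.$
By~\eqref{diss} the coefficient of $\pa_t^2$ in the equation is bounded away from
zero, so
\begin{equation}\label{normal}
\pa_t^2v=P_2v+P_1\pa_tv,
\end{equation}
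where $P_i$ is a differential operator of order $i$ in $y.$

Let $\|\cdot\|_\ell$ denote the norm of $L^2_tH^\ell_y.$ We say that $(H_\ell)$
holds if $\|\chi v\|_{\ell+1}+\|\pa_t(\chi v)\|_\ell$ is controlled for every
cut-off $\chi$ supported in the chart. Suppose that the $H^{-m}(O)$-norm of
$(v,\pa_tv)$ at height $t$ is at most $\cN t^{-N}.$ By~\eqref{normal} its
$t$-derivative satisfies the same bound in $H^{-m-2}(O),$ and integration from
$t_0$ lowers $N$ by one. We start from Lemma~\ref{lem.def}, with $N$ not an
integer. After finitely many steps we find that $(H_\ell)$ holds for some $\ell.$

We now show that $(H_\ell)$ implies $(H_{\ell+\frac16}).$ Let
$B=\chi_1\langle D_y\rangle^{\ell+\frac12}\chi,$ where $\chi_1$ is a cut-off equal
to $1$ near the support of $\chi,$ and set $w=Bv.$ Take $\varphi=B^*Bv$
in~\eqref{weak}. The right side is $O(\cN^2).$ The left side differs from
$\int M\nabla w\cdot\nabla\bar w$ by terms that contain a commutator of $B$ or
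$B^*$ with $M$ or $\nabla.$ Each of these pairs $\nabla v$ with $\nabla v$
through a tangential operator of order $2\ell,$ or else pairs $v$ with $v$ or
$\nabla v$ through one of order $2\ell+1.$ They too are $O(\cN^2).$
By~\eqref{diss},
\[
\|\pa_tw\|^2+\|t^{\frac12}\nabla_yw\|^2\leq\cN^2.
\]
For $k>0$ and $\phi\in\cC_c^\infty([0,\infty))$ we have
\[
k^{\frac43}\int_0^\infty|\phi|^2dt\leq C\int_0^\infty\bigl(|\phi'|^2+k^2t|\phi|^2\bigr)dt.
\]
Indeed, scaling reduces this to $k=1,$ where it follows from
$\int_0^1|\phi|^2\leq C\int_1^2|\phi|^2+C\int_0^2|\phi'|^2.$ Applying it to the
Fourier transform of $w$ in $y,$ we see that $\|w\|_{\frac23}$ is controlled. As
$(1-\chi_1)\langle D_y\rangle^{\ell+\frac12}\chi$ is smoothing, this proves
$(H_{\ell+\frac16}).$ Thus $(H_\ell)$ holds for all $\ell,$ and~\eqref{normal}
controls the higher $t$-derivatives.
\end{proof}

\subsection{A Positive Commutator at the Critical Curves}
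The Gauss map of $\pa K$ is a diffeomorphism, and $s=\nu_1^2+\nu_2^2-\lambda.$
Near each of the two components of $\Gamma$ we can therefore use coordinates
$(s,y,r),$ with $y\in\bbR/2\pi\bbZ$ defined by
\[
\nu=\bigl(\sqrt{\lambda+s}\,\cos y,\ \sqrt{\lambda+s}\,\sin y,\ \pm\sqrt{1-\lambda-s}\bigr).
\]
From now on $\nabla$ is the gradient in these coordinates, and integrals are taken
with respect to $ds\,dy\,dr.$ The coefficients $M$ and $\beta$ include the volume
density $\varrho>0.$ Let $M_0$ be the value of $M$ for $\eta=\sigma=0;$ then
$M=M_0+O(\eta+\sigma)$ in $\cC^\infty.$ The covector $\nu=\nabla r$ has constant
components, and
\begin{equation}\label{geom}
M_0\nu=\varrho W,\qquad M_0\nu\cdot\nu=\varrho s,\qquad
Ws>0\ \text{ on }\Gamma.
\end{equation}
The last statement holds because $Ws$ is twice the Euclidean Hessian of $r$
evaluated on $(W,W),$ and $W$ is a non-zero tangent vector along $\Gamma.$

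Let $\chi\in\cC_c^\infty((-\epsilon,\epsilon))$ equal $1$ near $0.$ We write
$\widehat{\chi f}(\tau,n),$ for $(\tau,n)\in\bbR\times\bbZ,$ for the Fourier
transform of $\chi(s)f(s,y).$

\begin{lemma}\label{lem.comm}
Let $\kappa\in\bbR.$ If $\epsilon,\eta$ and $\sigma$ are sufficiently small,
depending on $\kappa,$ then for every $k$ the norm
\begin{equation}\label{half}
\bigl\|\max(\tau+\kappa n,0)^{k}\,\widehat{\chi f}\bigr\|_{L^2(\bbR\times\bbZ)}
\end{equation}
is controlled. In addition, if $V$ is supported in
$\{|s|<\epsilon,\,r<\epsilon\},$ then
\begin{equation}\label{weakv}
\Bigl|\int vV\Bigr|\leq\cN\|V\|_{\cC^2}.
\end{equation}
\end{lemma}
\begin{proof}
Let $Y=\pa_s+\kappa\pa_y.$ By~\eqref{geom}, $(YM_0)\nu\cdot\nu=\varrho>0$ on
$\Gamma.$ At a point of $\Gamma$ the form $M_0$ has signature $(2,1),$ and $\nu$
is null. Hence $M_0$ is non-negative on the plane $\{W\cdot\xi=0\},$ and vanishes
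there only on multiples of $\nu.$ For $\theta_1$ large, $YM_0+\theta_1M_0$ is
positive definite on this plane. For $\theta_2$ large, adding
$\theta_2W\otimes W$ makes it positive definite on all covectors. Thus, if
$\epsilon,\eta$ and $\sigma$ are small, then
\begin{equation}\label{pos}
\Re(YM+\theta_1M)+\theta_2W\otimes W\geq c_1\Id\quad\text{for }|s|,r\leq\epsilon,
\end{equation}
where $c_1>0$ does not depend on $\eta.$ We multiply $M,\beta$ and $W$ by a
function of $s$ with values in $[0,1],$ which is supported in the chart and equals
$1$ near $[-\epsilon,\epsilon].$ They are then defined for all $s\in\bbR,$
and~\eqref{diss} still holds.

Let $D=-iY.$ For $k\geq1,$ and a large parameter $T\geq1,$ define the Fourier
multipliers
\[
\Lambda=(T^2+D^2)^{\frac12},\qquad G=(D+\Lambda)^k.
\]
They commute with $\nabla,$ and the derivative of $G$ with respect to $D$ is
$G'=kG\Lambda^{-1}.$ By a \emph{weight} we mean a product, $\mu,$ of real powers
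of $G$ and $\Lambda.$ As functions of a real variable, weights satisfy
$|\mu^{(i)}|\leq C\mu\Lambda^{-i}$ and
$\mu(t+t')\leq C\langle t'\rangle^N\mu(t),$ uniformly in $T.$ An operator $Q$
\emph{has order} $\mu$ if $(\mu\mu_1)^{-1}Q\mu_1$ is bounded on $L^2,$ uniformly
in $T,$ for each weight $\mu_1.$ If $b$ is smooth and compactly supported in $s,$
then $b$ has order $1,$ and
\begin{equation}\label{calc}
[\mu,b]\text{ has order }\mu\Lambda^{-1},\qquad
[\mu,b]+i(Yb)\mu'\text{ has order }\mu\Lambda^{-2}.
\end{equation}
To see this, shear $y$ so that $Y=\pa_s,$ write $b$ as a Fourier integral in $s,$
and apply Taylor's formula to $\mu(D)e^{it's}=e^{it's}\mu(D+t').$ Note that an
operator of order $\Lambda^{-1}$ has norm $O(T^{-1}).$

Now set
\[
v_1=\chi(s)\chi(Tr)v,\qquad w=G\Lambda^{-\frac12}v_1,\qquad e=\|\nabla w\|.
\]
Since $w$ vanishes for $r>\epsilon/T,$ Poincar\'e's inequality gives
\begin{equation}\label{poinc}
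T\|w\|+\|\Lambda w\|+\|w|_{r=0}\|\leq Ce,
\end{equation}
with $C$ independent of $k,T$ and $\eta.$ The derivatives of the cut-off are
supported away from $\Gamma.$ By~\eqref{weak} and Lemma~\ref{lem.away},
\begin{equation}\label{weak1}
\langle M\nabla v_1,\nabla\varphi\rangle=\langle\beta\cdot\nabla v_1,\varphi\rangle
+\langle h_1,\varphi\rangle+\langle h_2,\varphi|_{r=0}\rangle,
\end{equation}
where $h_1,h_2$ have fixed compact supports, and all of their derivatives are
controlled. Below, the constants in $O(\cdot)$ may depend on $k$ and $\eta,$ but
not on $T,$ while $\cN$ may also depend on $T.$

We first take $\varphi=G^2v_1.$ By~\eqref{calc} the left side of~\eqref{weak1} is
\[
\langle M\nabla Gv_1,\nabla Gv_1\rangle+\langle[G,M]\nabla v_1,G\nabla v_1\rangle,
\]
and the second term equals $-ik\langle(YM)\nabla w,\nabla w\rangle+O(T^{-1}e^2).$
On the right side,
\[
|\langle\beta\cdot\nabla v_1,G^2v_1\rangle|
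=|\langle G\Lambda^{-\frac12}(\beta\cdot\nabla v_1),\Lambda w\rangle|
\leq C_2\eta e^2+O(T^{-1}e^2),
\]
where $C_2$ is independent of $k$ and $\eta.$ The terms with $h_1,h_2$ are at most
$\cN e,$ by~\eqref{poinc}. Taking imaginary parts, and using~\eqref{diss}, we obtain
\begin{equation}\label{est1}
c\eta\|WGv_1\|^2+k\Re\langle(YM)\nabla w,\nabla w\rangle
\leq C_2\eta e^2+O(T^{-1}e^2)+\cN e.
\end{equation}
Next we take $\varphi=G^2\Lambda^{-1}v_1.$ The term containing $\beta$ is now
$O(e\|w\|),$ so
\begin{equation}\label{est2}
|\langle M\nabla w,\nabla w\rangle|\leq O(T^{-1}e^2)+\cN e.
\end{equation}
Commuting $\Lambda^{-\frac12}$ with the coefficients of $W$ gives
\begin{equation}\label{est3}
\|Ww\|^2\leq2T^{-1}\|WGv_1\|^2+O(T^{-2}e^2).
\end{equation}
Finally, let $\chi_1\in\cC_c^\infty((-\epsilon,\epsilon))$ equal $1$ near the
support of $\chi.$ Then
$(1-\chi_1(s))\nabla w=[G\Lambda^{-\frac12},\chi_1]\nabla v_1$ has norm
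$O(T^{-1}e).$ We can therefore apply~\eqref{pos} to $\nabla w,$ and integrate,
with an error that is $O(T^{-2}e^2).$ Combining the result
with~\eqref{est1}--\eqref{est3} gives
\[
kc_1e^2\leq\bigl(C_2\eta+O(T^{-1})\bigr)e^2
+\bigl(2k\theta_2T^{-1}-c\eta\bigr)\|WGv_1\|^2+\cN e.
\]
We require that $C_2\eta\leq c_1/2,$ which does not involve $k,$ and then take $T$
large. It follows that $e$ is controlled.

By~\eqref{poinc}, $G\Lambda^{-\frac12}(\chi f)$ is controlled in $L^2.$ Since $k$
is arbitrary, this proves~\eqref{half}. For $k=1$ the symbol of
$G\Lambda^{-\frac12}$ is bounded below by a multiple of that of
$\langle D\rangle^{-\frac32}.$ This proves~\eqref{weakv} with $v_1$ in place of
$v,$ and $v-v_1$ is controlled by Lemma~\ref{lem.away}.
\end{proof}

\subsection{The Remaining Frequencies}
As $\kappa$ varies, the half spaces $\{\tau+\kappa n>0\}$ cover everything but the
ray $\{\tau\leq0,\,n=0\}.$ Near this ray one of the two normal frequencies becomes
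infinite at $\Gamma,$ but the other stays finite and simple. We use only the finite one.

\begin{lemma}\label{lem.wkb}
There is a $\kappa\geq1$ so that, if $\epsilon,\eta$ and $\sigma$ are sufficiently
small, then for every $N$ the supremum of
$\langle(\tau,n)\rangle^N|\widehat{\chi f}(-\tau,-n)|$ over the cone
$\{\tau\geq\kappa|n|/2\}$ is controlled.
\end{lemma}
\begin{proof}
For a unit covector $\xi_0$ in the variables $(s,y),$ and $r=0,$ consider the
polynomial
\[
\Pi(\mu)=M(\xi_0+\mu\nu)\cdot(\xi_0+\mu\nu).
\]
If $s=\eta=\sigma=0$ and $\xi_0=ds,$ then~\eqref{geom} shows that $\Pi$ is a real
linear function, with slope $2\varrho\,Ws>0.$ By the implicit function theorem we
can choose $\kappa$ so that, for $\xi_0$ in the cone and $s,\eta,\sigma$ small,
$\Pi$ has a smooth, bounded root $\mu(s,y,\xi_0),$ with $\Re\Pi'(\mu)\geq c>0$ and
$\Im\mu=O(\eta+\sigma).$ The real covector $\xi=\xi_0+(\Re\mu)\nu$ satisfies
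$2\varrho W\cdot\xi=\Pi'(\mu)+O(\eta+\sigma).$ Hence~\eqref{diss} gives
$\Im\Pi(\Re\mu)\leq-c\eta.$ Taking the imaginary part of
\[
0=\Pi(\mu)=\Pi(\Re\mu)+i(\Im\mu)\,\Pi'\bigl(\Re\mu+\tfrac i2\Im\mu\bigr),
\]
we conclude that $\Im\mu\geq c\eta.$

Let $\cL=\Div(jM\nabla\,\cdot\,)$ and $\cB=j\nu\cdot M\nabla.$ Write
$(\tau,n)=\xi_0/h.$ As $\widehat{\chi f}$ is bounded by $C\|f\|_{L^2},$ we may
assume that $h\leq1.$ We construct a test function
\[
V=\chi(r)\,e^{i(\tau s+ny)}e^{i\mu r/h}\sum_{l=0}^Nh^{l+1}V_l(s,y,r/h),
\]
where the $V_l$ are polynomials in $t=r/h.$ Conjugate $h^2\cL$ by the
exponentials, and expand its coefficients in Taylor series at $r=0.$ The result is
a formal series $\sum h^l\cL_l$ of differential operators in $(s,y,t),$ whose
coefficients are polynomials in $t.$ With $D_t=-i\pa_t,$ the leading terms of
$h^2\cL$ and $h\cB$ are
\[
\cL_0=-j\bigl(\Pi'(\mu)+(M\nu\cdot\nu)D_t\bigr)D_t,\qquad
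\cB_0=ij\bigl(\tfrac12\Pi'(\mu)+(M\nu\cdot\nu)D_t\bigr).
\]
Since $\Pi'(\mu)\neq0,$ the first factor of $\cL_0$ is invertible on polynomials,
whether or not $M\nu\cdot\nu$ vanishes. So $\cL_0$ maps the polynomials onto
themselves, its null-space consists of the constants, and $\cB_0$ does not
annihilate the constants. We can therefore choose the $V_l$ recursively, supported
over the support of $\chi(s),$ and with uniformly bounded smooth coefficients, so that
\[
\cB V|_{r=0}=\chi(s)e^{i(\tau s+ny)}+O(h^N),\qquad\|\cL V\|_{\cC^2}=O(h^{N-2}).
\]
Here we use that $|e^{i\mu t}|\leq e^{-c\eta t},$ which absorbs the powers of $t,$
and the errors coming from $\chi(r).$

Since $\cL v=0$ and $\cB v=\varrho g,$ Green's identity gives
\[
\int_{r=0}f\,\cB V=\int_{r=0}\varrho gV-\int v\,\cL V.
\]
The first term on the right is $O(h^N)\|g\|_{\cC^N},$ by integration by parts, and
the second is at most $\cN h^{N-2},$ by~\eqref{weakv}. The left side is
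$\widehat{\chi f}(-\tau,-n)+O(h^N)\|f\|_{L^2}.$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.key}]
Take $\kappa$ from Lemma~\ref{lem.wkb}. Then fix $\epsilon,\eta$ and $\sigma_0$ so
that Lemma~\ref{lem.wkb} holds, and Lemma~\ref{lem.comm} holds for both $\kappa$
and $-\kappa,$ at both components of $\Gamma.$ Outside of the cone
$\{-\tau\geq\kappa|n|/2\}$ we have $\tau+\kappa|n|\geq c|(\tau,n)|.$ The two
lemmas therefore control every Sobolev norm of $\chi f.$ The rest of $f$ is
controlled by Lemma~\ref{lem.away}.
\end{proof}

\section{The Outgoing Solution}\label{sec5}
\subsection{Existence via the Limiting Absorption Principle}
\begin{proof}[Proof of Theorem~\ref{thm2}]
Suppose that $\zeta_n\to\lambda,$ with $\Im\zeta_n>0,$ and that $g_n\to g$ and
$f_n\to f$ in $\cC^\infty(\pa K),$ where $f_n$ is the boundary value of the
solution with data $(\zeta_n,g_n).$ By~\eqref{green},~\eqref{decomp2} and
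Lemma~\ref{lem.free}, these solutions converge in
$H^\gamma_{\loc}(\overline\Omega),$ and their extensions by zero converge to
$E_\lambda*\rho_\lambda(f,g).$ This function vanishes on $K.$ It therefore defines
a regular, outgoing solution of~\eqref{bvp}, with boundary value $f.$

We claim that, for some $m_0,$
\begin{equation}\label{apriori}
\|f_\zeta\|_{L^2}\leq C\|g\|_{H^{m_0}}\quad\text{for }\lambda\in\cI,\ 0<\sigma\leq\sigma_0.
\end{equation}
If not, then there are $(\zeta_n,g_n)$ with $\|f_n\|_{L^2}=1$ and
$\|g_n\|_{H^n}\leq1/n.$ As $\sigma\|f_\zeta\|_{L^2}\leq C\|g\|_{L^2},$
by~\eqref{var}, we must have $\Im\zeta_n\to0.$ By Lemma~\ref{lem.key} we can pass
to a subsequence along which $\zeta_n$ converges, and $f_n\to f$ in $\cC^\infty.$
The limit is a regular, outgoing solution with $g=0$ and $\|f\|_{L^2}=1.$ This
contradicts Theorem~\ref{thm1}.

For a fixed $g,$ Lemma~\ref{lem.key} and~\eqref{apriori} show that $f_\zeta$ is
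bounded in $\cC^\infty(\pa K).$ Every limit point, as $\zeta\to\lambda,$ gives a
regular, outgoing solution, and by Theorem~\ref{thm1} there is at most one. This
proves existence and convergence.

It remains to prove the H\"older continuity. Let $u=u_\zeta,$ and let $u'$ be the
solution of~\eqref{var} with data $g'$ and boundary value $f'.$
Differentiating~\eqref{var} gives
\[
\pa_\zeta\int_{\pa K}g'f_\zeta\,dS=-\int_\Omega\nabla u\cdot\nabla u'.
\]
Set $Q=A_\zeta\nabla u\cdot\nabla u',$ so that $\int_\Omega Q=-\int_{\pa K}gf'.$
We have the identities
\begin{gather*}
(1-\zeta)\nabla u\cdot\nabla u'=Q+u_zu'_z,\\
\Div\bigl[zu_zA_\zeta\nabla u'+zu'_zA_\zeta\nabla u-zQe_3\bigr]=-2\zeta u_zu'_z-Q.
\end{gather*}
The gradients are $O(|x|^{-2}),$ so there is no contribution from infinity. Hence
the derivative is a linear combination, with bounded coefficients, of
$\int_{\pa K}gf'$ and
\begin{equation}\label{rellich}
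\int_{\pa K}z\,(u_zg'+u'_zg-\nu_3Q)\,dS.
\end{equation}
On $\pa K$ we have $A_\zeta\nu\cdot\nu=s-i\sigma.$ With $\nabla_T$ the tangential
gradient,
\[
\nabla u=\nabla_Tf_\zeta+\frac{g-\nu\cdot A_\zeta\nabla_Tf_\zeta}{s-i\sigma}\,\nu.
\]
In $Q$ the product of the normal components is multiplied by $s-i\sigma.$ The
integrand in~\eqref{rellich} therefore has the form $h/(s-i\sigma),$ where
$\|h\|_{\cC^1}\leq C\|g\|_{H^m}\|g'\|_{H^m},$ for some $m.$ Since $ds\neq0$ on
$\Gamma,$ the integral is $O(\|h\|_{\cC^1}),$ uniformly in $\sigma.$ Thus
$f_\zeta$ is Lipschitz in $H^{-m}(\pa K).$ By interpolation it is H\"older
continuous in every Sobolev norm. The statement for $u_\zeta$ now follows
from~\eqref{green},~\eqref{decomp2} and Lemma~\ref{lem.free}.
\end{proof}

\subsection{The Limiting Amplitude Principle}
Define a self-adjoint operator $P$ on $\cH,$ with $0\leq P\leq1,$ and an element
$\mathfrak g\in\cH$ by
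\begin{equation}\label{defP}
\langle Pu,\varphi\rangle_\cH=\int_\Omega\nabla'u\cdot\nabla'\bar\varphi,\qquad
\langle\mathfrak g,\varphi\rangle_\cH=-\int_{\pa K}g\bar\varphi\,dS.
\end{equation}
Then $u_\zeta=(P-\zeta)^{-1}\mathfrak g.$ If the body is set in motion at $t=0,$
in a fluid at rest, then the potential in~\eqref{pot} solves
\begin{equation}\label{ivp}
\pa_t^2\psi+P\psi=e^{-i\omega t}\mathfrak g,\qquad\psi(0)=\pa_t\psi(0)=0.
\end{equation}

\begin{theorem}\label{thm3}
Let $g\in\cC^\infty(\pa K)$ and $0<\omega<1.$ The pressure defined
by~\eqref{pot} and~\eqref{ivp} satisfies
\begin{equation}
\lim_{t\to\infty}e^{i\omega t}p(t)=i\omega(1-\omega^2)\,u_{\omega^2}
\quad\text{in }L^2_{\loc}(\overline\Omega).
\end{equation}
\end{theorem}
\begin{proof}
From Duhamel's formula we obtain
\begin{equation}\label{duh}
e^{i\omega t}p(t)=i\omega\mathfrak g
-\int_0^te^{i\omega t'}(1-P)\cos(t'\sqrt P)\,\mathfrak g\,dt'.
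\end{equation}
The integral is the function
\[
(1-\tau^2)\sum_\pm\frac{e^{i(\omega\pm\tau)t}-1}{2i(\omega\pm\tau)}
\]
of $\tau=\sqrt P,$ applied to $\mathfrak g.$ Let $\theta\in\cC_c^\infty((0,1))$
equal $1$ near $\omega.$ The $+$ term, and $1-\theta(\tau)$ times the $-$ term,
have no singularity. The spectrum of $P$ is absolutely continuous, by
Theorem~\ref{thm4} in the appendix. By the Riemann--Lebesgue lemma their
contributions converge weakly in $\cH,$ and hence strongly in
$L^2_{\loc}(\overline\Omega).$

Theorem~\ref{thm2}, its complex conjugate, and Stone's formula show that the
remaining contribution has the form
\[
\int\phi(\tau)\frac{e^{i(\omega-\tau)t}-1}{\omega-\tau}\,d\tau,
\]
where $\phi$ is compactly supported, and H\"older continuous with values in
$L^2_{\loc}(\overline\Omega).$ This converges when $\phi$ is replaced by
$\phi(\omega)\theta.$ It also converges for the difference, as
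$(\phi-\phi(\omega)\theta)/(\omega-\tau)$ is integrable.

The integral in~\eqref{duh} therefore has a limit as $t\to\infty,$ which must equal
its Abel limit. With $\zeta=(\omega+i\delta)^2$ and $\delta>0,$ we have
\[
\int_0^\infty e^{i(\omega+i\delta)t}(1-P)\cos(t\sqrt P)\,\mathfrak g\,dt
=-i(\omega+i\delta)\bigl[(1-\zeta)u_\zeta-\mathfrak g\bigr].
\]
Letting $\delta\to0^+,$ and using Theorem~\ref{thm2}, completes the proof.
\end{proof}

\section{Conclusion}
We have shown that the radiation problem for internal waves is well posed outside
of every smooth body of positive curvature, at every frequency below the buoyancy
frequency. The radiation condition, the limiting absorption principle and the
limiting amplitude principle all select the same solution. In particular, the
analytic continuation used to find the explicit solutions has a limit for all of
these bodies.

Several questions remain. Theorem~\ref{thm1} gives uniqueness among solutions with
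smooth boundary values; we have not determined how singular these could be allowed
to be along $\Gamma.$ For convex bodies with edges or flat faces we prove only the
spectral result in the appendix. For non-convex bodies~\eqref{imQ} fails, and rays
may be trapped. We also do not treat viscosity, or rotation, which adds an oblique
term to the boundary condition.

\appendix
\section{Appendix: The Spectrum for an Arbitrary Convex Body}\label{app}
The operator $P$ in~\eqref{defP} is defined for any convex body. Here we show that
it has neither trapped modes nor singular continuous spectrum. The argument does
not use Sections~\ref{sec3}--\ref{sec5}. The idea of showing that distant sources
are both absolutely continuous and cyclic is used, for lattice Schr\"odinger
operators, by Jak\v si\'c and Last in~\cite{JL}.

\begin{theorem}\label{thm4}
If $K\subset\bbR^3$ is a compact convex set with non-empty interior, then the
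spectrum of $P$ is $[0,1],$ and is purely absolutely continuous.
\end{theorem}
\begin{proof}
If $\phi\in\cC_c^\infty(\Omega)$ is non-zero, and $\xi$ is a unit vector with
$|\xi'|^2=\lambda,$ then $n^{-1}e^{inx\cdot\xi}\phi$ is a Weyl sequence for
$\lambda.$ So the spectrum is $[0,1].$ If $Pu=0,$ then $\nabla'u=0,$ and if
$Pu=u,$ then $\pa_zu=0.$ Each point of $\Omega$ lies on a horizontal, and on a
vertical, half line contained in $\Omega.$ As $u\in L^6,$ it follows that $0$ and
$1$ are not eigenvalues.

Let $h$ be a function whose Fourier transform in $x'$ belongs to
$\cC_c^\infty((\bbR^2\setminus\{0\})\times(R,\infty)).$ Define $\mathfrak h\in\cH$
by $\langle\mathfrak h,\varphi\rangle_\cH=\int h\bar\varphi.$ For $0<\lambda<1,$
let $\phi$ be the solution of $-L_\lambda\phi=h$ that vanishes for $z\leq R.$ Its
Fourier transform in $x'$ is
\[
\widetilde\phi(\xi',z)=\int_R^z
\frac{\sin(q_\lambda|\xi'|(z-z_1))}{\lambda q_\lambda|\xi'|}\,\tilde h(\xi',z_1)\,dz_1.
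\]
This is supported in a fixed annulus in $\xi',$ and it is bounded, as is its
$z$-derivative. Let $\phi_\delta=\theta(\delta z)\phi,$ where
$\theta\in\cC_c^\infty(\bbR)$ equals $1$ near $0.$ For small $\delta,$ and locally
uniformly in $\lambda,$
\[
\|\phi_\delta\|_\cH\leq C\delta^{-\frac12},\qquad
\|(P-\lambda)\phi_\delta-\mathfrak h\|_\cH\leq C\delta^{\frac12}.
\]
For the second bound, note that $L_\lambda\phi_\delta+h$ is $O(\delta^{\frac12})$
in $L^2,$ is supported in $z>R,$ and has horizontal frequencies in the annulus. It
is therefore the horizontal divergence of a field with the same bound. It follows
that
\[
\|1_{[\lambda-\delta,\lambda+\delta]}(P)\mathfrak h\|_\cH^2\leq C\delta,
\]
so $\mathfrak h$ lies in the absolutely continuous subspace. The same is true for
sources in $z<-R.$ An element of the singular subspace is orthogonal to all such
$\mathfrak h.$ For $|z|>R$ its Fourier transform in $x'$ is then supported at
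$\xi'=0.$ As it belongs to $L^6,$ it vanishes for $|z|>R.$

Let $u$ belong to the singular subspace, and let $m$ be its spectral measure. The
map $a\mapsto a(P)u$ is an isometry from $L^2(m)$ into the singular subspace. Let
$\chi_\epsilon$ be a mollifier supported in $\{|x|<\epsilon\}.$ For $x$ outside of
the convex set $K_\epsilon,$ the Riesz representation theorem gives
\[
\bigl(\chi_\epsilon*a(P)u\bigr)(x)=\int a(\lambda)U(x,\lambda)\,dm(\lambda),
\]
where $x\mapsto U(x,\cdot)$ is smooth with values in $L^2(m).$ This function
vanishes for $|z|>R+\epsilon.$ By~\eqref{defP}, $\Delta'a(P)u=\Delta Pa(P)u$ in
$\Omega,$ where $\Delta'$ is the horizontal Laplacian. Hence
$(\Delta'-\lambda\Delta)U=0.$ Using Fubini's theorem, and a countable dense set of
test functions, we see that for $m$-almost every $\lambda$ the function
$U(\cdot,\lambda)$ is a locally square integrable solution of $L_\lambda U=0$
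outside of $K_\epsilon,$ which vanishes for $|z|$ large. As $m$ is carried by
$(0,1),$ Lemma~\ref{lem.uc} shows that $U=0.$ Taking $a=1,$ and letting
$\epsilon\to0,$ we conclude that $u=0.$
\end{proof}

\end{document}
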